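\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\dee{\partial}
\newcommand\id{\operatorname{id}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dimH{\dim_{\mathcal H}}
\newcommand\II{\mathrm{II}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\no{\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Three- and four-period orbits]{Hausdorff dimension of three- and four-period orbits in multidimensional billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-period and four-period orbits of a sufficiently smooth billiard in $\R^d$ form a set of Hausdorff dimension at most $2d-3$, the value attained by the ball. In particular, Ivrii's conjecture holds for period four in every dimension. For period three a $\mathcal C^{2,1}$ boundary suffices, and in the plane this regularity is optimal. For a general period $n$ the bound fails in the plane below $\mathcal C^n$, while for smooth boundaries it follows from the local analytic form of Ivrii's conjecture.
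\end{abstract}

\maketitle

\section{Introduction}
\no
This paper gives sharp bounds for the size of the set $P^n$ of $n$-period orbits of a billiard in $\R^d$ when $n=3$ or $4$. Ivrii~\cite{ivrii} proved the two-term Weyl law for domains whose periodic orbits have measure zero, and conjectured that every smooth domain has this property. The case $n=3$, $d=2$ was settled by Rychlik~\cite{rychlik}, with other proofs in \cite{stojanov,wojtk}, and Vorobets~\cite{vorobets} treated $n=3$ for all $d$. Glutsyuk and Kudryashov~\cite{glku} settled $n=4$, $d=2$; see also~\cite{glutsyuk}. For the projective analogue, which is false, see \cite{fierobe,lucas}. As far as we know, no case with $n\ge4$ and $d\geq3$ has been proved before.

Let $\Gamma$ be the boundary of a domain in $\R^d$, $d\geq 2$, not necessarily convex, and let $\nu$ be its inward unit normal. The phase space consists of the pairs $(x,\xi)$ with $x\in\Gamma$, $|\xi|=1$, $\la\xi,\nu(x)\ra>0$. It has dimension $m=2d-2$. The billiard map $T$ is defined where the next collision is transversal, and $P^n$ is the set of fixed points of $T^n$. We call a set \emph{thin} if it is covered by countably many Lipschitz hypersurfaces, that is, graphs of Lipschitz functions in local coordinates. A thin subset of the phase space has measure zero and Hausdorff dimension at most $2d-3$.

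Merenkov and Zharnitsky~\cite{mz} proved that $\dimH P^3\le1$ for planar billiards with $\mathcal C^3$ boundary. They differentiate along $P^3$ an identity of Wojtkowski~\cite{wojtk} that relates curvature, perimeter and angle of reflection. In a ball, the regular $n$-gons inscribed in great circles form a family of dimension $2d-3$. One may therefore ask whether $\dimH P^n\le 2d-3$ for all $d$ and $n$, and how much smoothness this requires. Our first two theorems answer the first question for periods three and four.

\begin{theorem}\label{T:three}
Let $d\ge2$ and let $\Gamma$ be $\mathcal C^{2,\alpha}$, $0\le\alpha\le1$, where $\mathcal C^{2,0}=\mathcal C^2$. Then
\[
\dimH P^3\le 2d-3+\frac{1-\alpha}2 .
\]
If $\alpha=1$, then $P^3$ is thin.
\end{theorem}

\begin{theorem}\label{T:four}
If $d\ge3$ and $\Gamma$ is $\mathcal C^4$, then $P^4$ is thin. In particular, $P^4$ has measure zero and $\dimH P^4\le 2d-3$. There is an integer $r_0$ such that the same holds for $d=2$ whenever $\Gamma$ is $\mathcal C^{r_0}$.
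\end{theorem}

For $d\geq3$ the proof does not use the planar theorem of~\cite{glku}. Its main point is that the product of the four reflections along a skew quadrilateral is a nontrivial rotation, and this forces a relation between the curvature at a vertex and the two adjacent sides.

For $d=2$ we combine \cite{glku} with a result valid for all periods. A \emph{reflective system} consists of $n$ germs of real analytic hypersurfaces and a closed trajectory reflecting transversally from them in turn, such that all nearby trajectories also close up after $n$ reflections. The local analytic form of Ivrii's conjecture says that no such system exists.

\begin{theorem}\label{T:transfer}
Suppose that there is no reflective system of $n$ mirrors in $\R^d$. Then there is $r=r(d,n)$ with the following property. If $\Gamma$ is $\mathcal C^r$, then $T^n$ is nowhere tangent to the identity to order $r-1$, and $P^n$ is thin.
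\end{theorem}

The proof is local, so it applies to smooth systems of mirrors as well. For such systems the bound $2d-3$ is thus equivalent to Ivrii's conjecture. So is the absence of absolutely periodic orbits, conjectured by Safarov and Vassiliev~\cite{sv}. A reduction to analytic mirrors for sets of positive measure appears in~\cite{glku}.

In finite smoothness the bound cannot hold for all periods.

\begin{theorem}\label{T:example}
For every $n\ge3$ and $0<\alpha<1$ there is a convex planar billiard with $\mathcal C^{n-1,\alpha}$ boundary of positive curvature such that $\dimH P^n>1$.
\end{theorem}

Hence $\mathcal C^{2,1}$ is the exact H\"older threshold for the theorem of~\cite{mz}, and $r_0\geq4$. We do not prove Ivrii's conjecture for any $n\ge5$. We also do not determine $r_0$, or the best bound in Theorem~\ref{T:three} for $\alpha<1$.

Section~\ref{S:thin} collects two facts about zero sets. Sections~\ref{S:lin} and~\ref{S:two} derive identities satisfied by degenerate orbits. Section~\ref{S:formal} passes from formal to analytic solutions, and Section~\ref{S:flat} prepares the examples. The four theorems are proved in Section~\ref{S:proofs}. We write $A\lesssim B$ for $A\le CB$ with a constant $C$.

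\section{Thin sets}\label{S:thin}
\no
In this section all functions are defined on an open subset of $\R^m$.

\begin{lemma}\label{L:thin}
{\rm(a)} If $F$ is locally Lipschitz and the partial derivative $\dee_jF$ exists and is continuous, then $\{F=0,\ \dee_jF\ne0\}$ is thin.

{\rm(b)} If a $\mathcal C^k$ map vanishes on a set $A$, then its derivatives of order at most $k$ vanish on $A$ outside a thin set.
\end{lemma}
\no\emph{Proof.}
Write points as $(s,w)$, where $s$ is the $j$-th coordinate. Near a point with $\dee_jF\neq0$, any two zeros of $F$ satisfy $|s-s'|\lesssim|w-w'|$, so the zeros lie on a Lipschitz graph. This proves (a). For (b), apply (a) to the components of the map and then to their successive derivatives.
\qed

\medskip
When we \emph{differentiate an identity on $A$}, we mean that we apply (b) and remove a thin set from $A$. The next proof uses the sublevel set argument of Carbery, Christ and Wright~\cite{ccw}.

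\begin{lemma}\label{L:mixed}
Let $u\in\mathcal C^{1,\alpha}$, $0\le\alpha\le1$, and suppose that $\dee_2\dee_1u$ exists, is continuous and does not vanish. Then $\dimH\{u=0\}\le m-(1+\alpha)/2$. If $\alpha=1$, then $\{u=0\}$ is thin.
\end{lemma}
\no\emph{Proof.}
By Lemma~\ref{L:thin} it suffices to consider $\Sigma=\{u=0,\ Du=0\}$. If $\alpha=1$, apply Lemma~\ref{L:thin}(a) to $\dee_1u$.

In general we work in a small cube. The $\delta$-neighborhood of $\Sigma$ lies in $\{|u|\le\epsilon\}$ with $\epsilon=C\delta^{1+\alpha}$. Fix all variables but the first two, $s$ and $t$. Let $E$ be the resulting slice of $\{|u|\le\epsilon\}$, and let $E_s$ be its sections. If $t,t'\in E_s\cap E_{s'}$, then the mixed second difference of $u$ gives $|s-s'||t-t'|\lesssim\epsilon$. By the Cauchy--Schwarz inequality,
\[
|E|^2\lesssim\iint|E_s\cap E_{s'}|\,ds\,ds'\lesssim\iint\min\Big(1,\frac{\epsilon}{|s-s'|}\Big)ds\,ds'\lesssim\epsilon\log\frac1\epsilon .
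\]
So the $\delta$-neighborhood of $\Sigma$ has volume at most $\delta^{(1+\alpha)/2-o(1)}$, and the bound follows.
\qed

\section{The linearized billiard map}\label{S:lin}
\no
Write $(x_i,\xi_i)=T^i(x_0,\xi_0)$, $\ell_i=|x_{i+1}-x_i|$, $\nu_i=\nu(x_i)$ and $\sin\theta_i=\la\xi_i,\nu_i\ra$. If $R_i$ is the reflection in $\nu_i^\perp$, then $\xi_i=R_i\xi_{i-1}$. The reflection at $x_i$ is called \emph{normal} if $\xi_i=\nu_i$. For a $\mathcal C^r$ boundary all these are $\mathcal C^{r-1}$ functions on the phase space, and each of the pairs $(x_i,\xi_i)$ and $(x_i,x_{i+1})$ is a system of local coordinates. We put $S=-D\nu$ and $\II(w,w')=\la Sw,w'\ra$.

A point $p\in P^n$ is \emph{degenerate} if $D_pT^n=\id$. By Lemma~\ref{L:thin}, the nondegenerate points form a thin set.

\begin{lemma}\label{L:length}
Let $\Gamma$ be $\mathcal C^2$ and let $p\in P^n$ be degenerate. Near $p$ there is a $\mathcal C^2$ function $L(x_0,x_1)$ with $D^2L(p)=0$, whose critical points are the points of $P^n$ and whose critical values are their perimeters.
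\end{lemma}
\no\emph{Proof.}
Periodic orbits are the critical points of the perimeter on $\Gamma^n$. The kernel of its Hessian consists of the $n$-periodic variations of the trajectory. At $p$ all variations are periodic, so the subspace $\dot x_0=\dot x_1=0$ is a complement of the kernel, and the Hessian is nondegenerate on it. Hence the critical point equations at $x_2,\dots,x_{n-1}$ determine these points as $\mathcal C^1$ functions of $(x_0,x_1)$. Let $L$ be the resulting perimeter. Then $DL$ is the partial differential of the perimeter in $(x_0,x_1)$, so it is $\mathcal C^1$. The derivative of $(x_0,x_1)\mapsto(x_0,\dots,x_{n-1})$ at $p$ takes values in the kernel, so $D^2L(p)=0$.
\qed

\medskip
We use Jacobi fields, as in~\cite{wojtk}. Given a variation of a trajectory, let $y_i$ be the orthogonal projection of $\dot x_i$ to $\xi_i^\perp$. Define a symmetric operator $K_i$ on $\xi_i^\perp$ by
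\[
\la K_iy,y\ra=2\sin\theta_i\,\II(\hat y,\hat y),
\]
where $\hat y\in T_{x_i}\Gamma$ is the vector that projects to $y$. Differentiating the definition of $\xi_i$ and the reflection law gives
\[
\ell_i\dot\xi_i=R_{i+1}y_{i+1}-y_i,\qquad \dot\xi_i=R_i\dot\xi_{i-1}-K_iy_i .
\]
Identify $\xi_0^\perp$ with $\xi_i^\perp$ by $R_i\cdots R_1$. These equations become
\begin{equation}\label{E:jacobi}
\frac{y_{i+1}}{\ell_i}+\frac{y_{i-1}}{\ell_{i-1}}=C_iy_i,\qquad C_i=g_iI-K_i,\qquad g_i=\frac1{\ell_{i-1}}+\frac1{\ell_i}.
\end{equation}

For an $n$-period orbit let $V$ be the span of the $\xi_i$, and put $R=R_n\cdots R_1$. The space $V$ contains every $\nu_i$, and $R$ fixes $\xi_0$ and $V^\perp$. The orbit is degenerate exactly when all solutions of \eqref{E:jacobi} satisfy $y_{i+n}=Oy_i$, where $O=R^{-1}|_{\xi_0^\perp}$. We write $\tr_VK_i$ for the trace of the quadratic form $K_i$ on $V\cap\xi_i^\perp$.

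\begin{lemma}\label{L:trace}
Let $p\in P^4$ be degenerate, with $\dim V=3$. Then $R|_V$ is a rotation about $\xi_0$ through an angle $\psi\ne0$. If also $\psi\ne\pi$, then:

{\rm(a)} for every $i$, the operator $S$ at $x_i$ preserves $V\cap T_{x_i}\Gamma$, and $\tr_VK_i=2g_i$;

{\rm(b)} every vector of $V\cap T_{x_2}\Gamma$ equals $\dot x_2$ for some variation with $\dot x_0=0$.
\end{lemma}
\no\emph{Proof.}
If $R=I$, then $R_2R_1=R_3R_4$, so the four normals lie in a plane. The $\xi_i$ then have a common component orthogonal to this plane. It vanishes because $\sum\ell_i\xi_i=0$, and this contradicts $\dim V=3$.

Take the solution with $y_0=0$ and $y_1=\ell_0w$. Then $y_4=0$ and $y_5=\ell_0Ow$. Equation \eqref{E:jacobi} gives $y_2=\ell_0\ell_1C_1w$ for $i=1$, and $y_3=-\ell_3Ow$ for $i=4$. For $i=3$ and $i=2$ it now gives
\begin{equation}\label{E:frieze}
\ell_0\ell_1C_1=-\ell_2\ell_3C_3O,\qquad \ell_0\ell_1C_2C_1=\frac{\ell_0}{\ell_1}I-\frac{\ell_3}{\ell_2}O .
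\end{equation}
Thus $C_3O$ is symmetric, that is, $C_3O=O^{-1}C_3$. So $C_3$ preserves $\ker(O-I)=V^\perp$, and hence the plane $\Pi=V\cap\xi_0^\perp$. Since $\sin\psi\ne0$, it anticommutes on $\Pi$ with the rotation through $\pi/2$. Therefore it has trace zero on $\Pi$. This is (a) for $i=3$, and relabeling the vertices gives the other $i$. The second equation in \eqref{E:frieze} shows that $C_1$ is invertible on $\Pi$, which gives (b).
\qed

\section{Two consecutive reflections}\label{S:two}
\no
Triangles, and quadrilaterals with $\psi=\pi$, satisfy an identity that involves only one side and the perimeter. For the endpoints $x,y$ of a transversal chord put
\[
v=y-x,\quad h_0=\la v,\nu(x)\ra,\quad h_1=\la v,\nu(y)\ra,\quad N_0=\frac{\nu(x)}{h_0},\quad N_1=\frac{\nu(y)}{h_1},
\]
and define $\mu=\la N_0,N_1\ra$ and $\Phi(x,y)=|v|\,\mu$.

\begin{lemma}\label{L:phi}
Consider an $n$-period orbit of perimeter $L$ with $\dim V=n-1$. Suppose that $R$ acts on $V$ as $Q\colon w\mapsto2\la w,\xi_0\ra\xi_0-w$. Then $\Phi(x_0,x_1)=2/L$.
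\end{lemma}
\no\emph{Proof.}
Choose a nonzero $w\in V$ orthogonal to $\nu_2,\dots,\nu_{n-1}$. Then $\la w,\xi_i\ra$ is the same for $1\le i\le n-1$. Since $\sum\ell_i\xi_i=0$, we can scale $w$ so that this value is $-\ell_0$ and $\la w,\xi_0\ra=L-\ell_0$. From $\xi_0-\xi_{n-1}=2\la\xi_0,\nu_0\ra\nu_0$ we get $\la w,\nu_0\ra=L/(2\la\xi_0,\nu_0\ra)$.

The vector $R_{n-1}\cdots R_2\nu_1=-R_0Q\nu_1$ has the same inner product with $w$ as $\nu_1$. So $w$ is orthogonal to
\[
\nu_1+R_0Q\nu_1=2\la\nu_1,\xi_0\ra\xi_0-2\la Q\nu_1,\nu_0\ra\nu_0 .
\]
Substituting the values above gives $L\la\nu_0,\nu_1\ra=2\ell_0\la\xi_0,\nu_0\ra\la\xi_0,\nu_1\ra$, as required.
\qed

\begin{lemma}\label{L:hess}
Let $\Gamma$ be $\mathcal C^2$. The mixed derivative $D_yD_x\Phi$ exists and is continuous. It is nonzero at any point where $\Phi\ne0$, $D\Phi=0$, and neither normal is parallel to $v$.
\end{lemma}
\no\emph{Proof.}
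The vectors $a=N_1-\mu v$ and $a'=N_0-\mu v$ are tangent to $\Gamma$ at $x$ and at $y$, respectively. Put $b=N_1-v/|v|^2$ and $b'=N_0-v/|v|^2$. Direct differentiation gives
\begin{equation}\label{E:dphi}
\begin{aligned}
D_x\Phi(w)&=|v|\,\la\mu b-S_xa/h_0,\,w\ra,\\
D_y\Phi(w)&=-|v|\,\la\mu b'+S_ya'/h_1,\,w\ra .
\end{aligned}
\end{equation}
The first formula is continuously differentiable in $y$, which proves the first claim.

At the given point, rescale so that $|v|=1$. Write $N_j=v+c_j$, where $c_j\perp v$ and $c_j\ne0$. Then
\[
\mu=1+\la c_0,c_1\ra,\quad b=c_1,\quad b'=c_0,\quad a=(1-\mu)v+c_1,\quad a'=(1-\mu)v+c_0 .
\]
Fix $x$ and move $y$ with velocity $a'$. Then $|v|$ has derivative $1-\mu$, and $\dot\Phi=0$ gives $\dot\mu=-\mu(1-\mu)$. Also $\dot h_0/h_0=1-\mu+|c_0|^2$. The equation $D_y\Phi=0$ shows that $\dot N_1-\mu c_0$ is a multiple of $N_1$. Since $\la v,N_1\ra\equiv1$ and $\la a',N_1\ra=0$, we have $\la v,\dot N_1\ra=0$, so $\dot N_1=\mu c_0$. It follows that
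\[
\dot a=0,\qquad \dot b=(1-\mu)(v-c_0).
\]
Finally, $D_x\Phi=0$ gives $\la S_xa,a\ra/h_0=\mu|c_1|^2$. We differentiate the first formula in \eqref{E:dphi}, with $w$ fixed and equal to the initial value of $a$, and obtain
\begin{align*}
D_yD_x\Phi(a,a')&=-\mu(1-\mu)|c_1|^2+2\mu(1-\mu)^2+\mu|c_1|^2(1-\mu+|c_0|^2)\\
&=\mu\big(2\la c_0,c_1\ra^2+|c_0|^2|c_1|^2\big)\ne0.\qed
\end{align*}

\begin{proposition}\label{P:half}
Let $\Gamma$ be $\mathcal C^{2,\alpha}$. Let $A$ be the set of degenerate points of $P^n$ that have no normal reflections and satisfy the hypotheses of Lemma~\ref{L:phi}. Then $\dimH A\le m-(1+\alpha)/2$, and $A$ is thin if $\alpha=1$.
\end{proposition}
\no\emph{Proof.}
It suffices to work near a point $p\in A$. With $L$ from Lemma~\ref{L:length}, the function $u=\Phi-2/L$ is $\mathcal C^{1,\alpha}$ and vanishes on $A$. If $Du(p)\ne0$, then near $p$ the set $A$ lies in a $\mathcal C^1$ hypersurface. Otherwise $D\Phi(p)=0$, because $DL(p)=0$. As $D^2L(p)=0$, Lemma~\ref{L:hess} shows that $\dee_2\dee_1u$ is continuous and nonzero near $p$ in suitable coordinates. Now apply Lemma~\ref{L:mixed}.
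\qed

\section{Formal and analytic solutions}\label{S:formal}
\no
Let $\R\{Y\}$ be the ring of real polynomials in finitely many unknown functions $Y$ of $z\in\R^m$ and in their partial derivatives. The next lemma is a real version of Ritt's theorem of zeros; compare \cite{ritt,ppr,tressl}. Its proof uses characteristic sets \cite[Ch.~IX]{ritt} and the following two theorems.

\emph{Artin--Lang} \cite[Theorem~4.1.2]{bcr}. A finitely generated $\R$-algebra that embeds in an ordered field has an $\R$-algebra homomorphism to $\R$.

\emph{Riquier} \cite[Ch.~VIII]{ritt}. Rank the derivatives by total order, then lexicographically by multi-index, then by the index of the unknown. Consider a passive orthonomic analytic system for this ranking. Prescribe the parametric Taylor coefficients at a point, in the domain of analyticity of the system, so that they form convergent series. Then there is a unique analytic solution with these coefficients.

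\begin{lemma}\label{L:ritt}
Let $F_1,\dots,F_k\in\R\{Y\}$. Suppose that for each $N$ the algebraic equations $\dee^\beta F_j=0$, $|\beta|\le N$, have a real solution. Then the system $F_1=\dots=F_k=0$ has a real analytic solution on some open set.
\end{lemma}
\no\emph{Proof.}
The given solutions define a homomorphism $\phi$ from $\R\{Y\}$ to an ultrapower $\R^*$ of $\R$ that annihilates every $\dee^\beta F_j$. The Taylor homomorphism
\[
F\mapsto\sum_\beta\phi(\dee^\beta F)\,z^\beta/\beta!\in\R^*[[z]]
\]
commutes with derivatives. Its kernel $\mathfrak p$ is a prime differential ideal containing the $F_j$. Since the domain $\R^*[[z]]$ can be ordered, $\R\{Y\}/\mathfrak p$ embeds in an ordered field.

Let $A_1,\dots,A_s$ be a characteristic set of $\mathfrak p$ for the above ranking, and let $H\notin\mathfrak p$ be the product of its initials and separants. Put $B=(\R\{Y\}/\mathfrak p)[1/H]$. Let $B_0\subseteq B$ be generated by $1/H$ and the finitely many derivatives occurring in the $A_j$. The parametric derivatives, which are those that are not derivatives of a leader, are algebraically independent in $B$. The leaders are algebraic over the parametric derivatives in $B_0$. Each proper derivative of a leader is a polynomial in $1/H$ and in derivatives of lower rank. Hence $B$ is a polynomial ring over $B_0$ in the remaining parametric derivatives.

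By the Artin--Lang theorem there is a homomorphism $B_0\to\R$. Extend it to $B$ by sending the remaining parametric derivatives to zero. The corresponding Taylor series is a real formal zero of $\mathfrak p$ with $H\neq0$ at the origin, and it has only finitely many nonzero parametric coefficients.

The separants do not vanish at this point, so near it the equations $A_j=0$ can be solved analytically for their leaders. The resulting orthonomic system is passive. Indeed, the set $\{A_1=\dots=A_s=0,\ H\ne0\}$ is the variety of $B_0$, so the construction just given yields a formal solution for all nearby values of the parametric derivatives. By Riquier's theorem our series converges.
\qed

\section{Orbits of high degeneracy}\label{S:flat}
\no
In this section $d=2$ and $n\ge3$. Callis~\cite{callis} found billiards in which a power of $T$ is tangent to the identity to any given finite order. We need explicit control of the period, and a way to move such an orbit.

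Choose pairwise independent vectors $v_i\in\R^2$, $i\in\Z/n\Z$, close to $(\cos\frac{2\pi i}n,\sin\frac{2\pi i}n)$. Take a nearly regular convex polygon with vertices $x_i$ and side lengths $\ell_i=\det(v_i,v_{i+1})$. Let $\nu_i$ be the inner unit bisector at $x_i$, and let $e_i\perp\nu_i$ be the unit vector pointing in the direction of motion. We consider the mirrors
\[
t\mapsto x_i+te_i+f_i(t)\nu_i ,
\]
where $f=(f_i)$ is an $n$-tuple of polynomials of degree less than $n$.

First take $f_i=k_it^2/2$. In terms of $w_i=\dot t_i\sin\theta_i=(-1)^iy_i$, equation \eqref{E:jacobi} reads
\[
\frac{w_{i+1}}{\ell_i}+\frac{w_{i-1}}{\ell_{i-1}}=\Big(\frac{2k_i}{\sin\theta_i}-g_i\Big)w_i .
\]
The vector $v_{i+1}/\ell_i+v_{i-1}/\ell_{i-1}$ is parallel to $v_i$. So we can choose the $k_i$ in such a way that both coordinates of $(v_i)$ solve this equation. Then the orbit is degenerate. Moreover $k_i>0$, because in the regular case $2k_i/\sin\theta_i=(2+2\cos\frac{2\pi}n)/\ell_i$.

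Put $z=(t_0,t_1)$. The construction of Lemma~\ref{L:length} gives the vertex parameters $t^f(z)\in\R^n$ and the perimeter $L_f(z)$. They are analytic in $(f,z)$ when $z$ is near $0$ and the $2$-jets of the $f_i$ at $0$ are near the chosen ones. The linear forms $Dt_i^f(z)$ are pairwise independent, because the $v_i$ are. Call the pair $(f,z)$ \emph{flat} if $D^jL_f(z)=0$ for $1\le j<n$.

\begin{lemma}\label{L:flat}
There is a flat pair $(f^0,0)$ with $f^0_i=k_it^2/2+O(t^3)$, and it has a neighborhood with the following property. If $(f,z)$ is a flat pair in this neighborhood, $\delta$ is small and $|z'-z|\le\delta$, then there is a flat pair $(f',z')$ such that
\begin{equation}\label{E:move}
|t^{f'}(z')-t^f(z')|\lesssim\delta^2,\qquad |(f_i'-f_i)^{(j)}(t)|\lesssim\delta\rho^{\,n-1-j}
\end{equation}
whenever $0\le j<n$, $\delta\le\rho\le1$ and $|t-t_i^f(z)|\lesssim\rho$. Here $f'$ denotes a new tuple, and the constants are uniform.
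\end{lemma}
\no\emph{Proof.}
Fix a pair $(f,z)$ and $1\le j<n$, and put $f_i^c=f_i+c_i(t-t_i^f(z))^j$. The perimeter is stationary in the eliminated variables, so
\[
\frac{\dee}{\dee c_i}L_{f^c}(\zeta)=a_i(\zeta)\big(t_i^{f^c}(\zeta)-t_i^f(z)\big)^j .
\]
Here $a_i$ is the derivative of the perimeter when the $i$-th vertex moves along $\nu_i$. It is close to $-2\sin\theta_i$. Thus the differential of $c\mapsto D^jL_{f^c}(z)$ at $c=0$ is
\[
c\mapsto j!\sum_ia_ic_i(Dt_i^f)^j .
\]
This map is onto, since the $j$-th powers of $n>j$ pairwise independent linear forms span the binary forms of degree $j$. If $j\ge2$, then $t^{f^c}(z)=t^f(z)$, so the derivatives of $L_{f^c}$ at $z$ of order less than $j$ do not depend on $c$. If $j\ge3$, then $a_i(z)$ and $Dt_i^{f^c}(z)$ do not depend on $c$ either, so $D^jL_{f^c}(z)$ is affine in $c$.

Starting from $f_i=k_it^2/2$ and $z=0$, we can therefore cancel the derivatives of orders $3,\dots,n-1$ in turn. This gives $f^0$.

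Now let $(f,z)$ be flat. Then $|D^jL_f(z')|\lesssim\delta^{n-j}$. By the implicit function theorem we cancel these derivatives at $z'$ for $j=1,\dots,n-1$ in turn. The $j$-th correction has $|c|\lesssim\delta^{n-j}$, so it preserves the bounds on the derivatives of higher order. Only the first correction moves $t^f(z')$, and it does so by $O(\delta^{n-1})$. Summing the corrections gives \eqref{E:move}.
\qed

\section{Proofs of the main results}\label{S:proofs}

\subsection{Proof of Theorem~\ref{T:three}}
A three-period orbit is a triangle with noncollinear vertices. So $\dim V=2$ and no reflection is normal. The map $R|_V$ reverses orientation and fixes $\xi_0$, so it equals $Q$. Thus Proposition~\ref{P:half} applies to all degenerate points of $P^3$, and the other points form a thin set.
\qed

\subsection{Proof of Theorem~\ref{T:four} for $d\ge3$}
The nondegenerate points and the orbits with a normal reflection form thin sets, and we discard them. The points with $\dim V=3$ and $\psi=\pi$ form a thin set by Proposition~\ref{P:half}. Two cases remain. In each we differentiate finitely many identities and reach a contradiction at every point that has not been removed.

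\medskip
\no\emph{Case 1: $\dim V=3$ and $\psi\ne\pi$.}
Let $F$ be the trace of the form $K_1$ on the plane $\xi_1^\perp\cap\operatorname{span}(\xi_0,\xi_1,\xi_2)$, minus $2g_1$. This is a $\mathcal C^2$ function, and it vanishes on our set by Lemma~\ref{L:trace}. So we may assume that its first and second derivatives vanish at the point under consideration.

Keep $x_1$ and $V$ fixed, and let the outgoing direction $\xi$ vary on the unit sphere of $V$ near $\xi_1$. The incoming direction stays in $V$, and the next collision point stays in $x_1+V$. By Lemma~\ref{L:trace}(a), the normal at that point stays within $O(|\xi-\xi_1|^2)$ of $V$. So the plane in the definition of $F$ is within $O(|\xi-\xi_1|^2)$ of $V\cap\xi^\perp$. The latter plane is invariant under $K_1$, again by Lemma~\ref{L:trace}(a). Hence the traces on the two planes differ by $O(|\xi-\xi_1|^4)$, and
\begin{equation}\label{E:G}
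G(\xi)=\rho_0(\xi)+\rho_2(\xi)+o(|\xi-\xi_1|^2),
\end{equation}
where $G=\frac12\tr_VK_1$, $\rho_0=1/\ell_0$ and $\rho_2=1/\ell_1$. We extend these three functions to $V$ as homogeneous functions of degree one, and compute their Laplacians at $\xi_1$. Put
\[
q_i=g_i/\sin^2\theta_i .
\]

Write $\xi=\xi'+s\nu_1$ with $\xi'\perp\nu_1$, and let $H$ be the trace of $\II$ on $V\cap T_{x_1}\Gamma$. The definition of $K_1$ gives $G=Hs+\II(\xi',\xi')/s$. Therefore
\[
\Delta G=\frac{2H}s+\frac{2\,\II(\xi',\xi')}{s^3}=\frac{2G}{s^2},\qquad\text{so}\qquad\Delta G(\xi_1)=2q_1 .
\]
Next, $\rho_2(x-x_1)=1$ for $x\in\Gamma\cap(x_1+V)$ near $x_2$. By Euler's identity, $|\nabla\rho_2|=1/(\ell_1\sin\theta_2)$ at $x_2-x_1$. Differentiating twice along the mirror and using homogeneity, we get
\[
D^2\rho_2(\xi_1)(w,w)=\II(w,w)/\sin\theta_2\quad\text{for }w\in V\cap T_{x_2}\Gamma .
\]
Since $\xi_1$ lies in the kernel of $D^2\rho_2(\xi_1)$, it follows that
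\[
\Delta\rho_2(\xi_1)=\frac{\tr_VK_2}{2\sin^2\theta_2}=q_2 .
\]
The function $\rho_0$ is obtained in the same way from the mirror at $x_0$, composed with the isometry $-R_1$. So $\Delta\rho_0(\xi_1)=q_0$. Now \eqref{E:G} yields $2q_1=q_0+q_2$. The same argument at $x_3$ yields $2q_3=q_2+q_0$. Hence $q_1=q_3$.

Put $\sigma=\ell_0+\ell_1$, $\sigma'=\ell_2+\ell_3$ and $h=|x_2-x_0|$. The law of cosines gives $\sigma^2-h^2=4\ell_0\ell_1\sin^2\theta_1$, so
\[
q_1=\frac{4\sigma}{\sigma^2-h^2},\qquad q_3=\frac{4\sigma'}{\sigma'^2-h^2}.
\]
This expression is strictly decreasing in $\sigma>h$. Therefore $\sigma=\sigma'$ on our set.

We differentiate this identity along the variations with $\dot x_0=0$. For them $\dot x_4=0$, so $\dot\sigma=\la\xi_1,\dot x_2\ra=-\dot\sigma'$. Thus $\la\xi_1,\dot x_2\ra=0$. By Lemma~\ref{L:trace}(b), the vector $\xi_1\in V$ is orthogonal to $V\cap T_{x_2}\Gamma$. So the reflection at $x_2$ is normal, a contradiction.

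\medskip
\no\emph{Case 2: $\dim V=2$.}
We first show that the mirrors osculate concentric spheres. Let $x,y$ be adjacent vertices, in either order. On our set $(y-x)\wedge\nu(x)\wedge\nu(y)=0$. Differentiate this in $y$ along a unit vector $\zeta\perp V$, which exists because $d\geq3$, and contract the result with $\zeta$. We obtain
\begin{equation}\label{E:meet}
\nu(x)\wedge\big(\nu(y)+\kappa_y(y-x)\big)=0,\qquad\kappa_y=\II_y(\zeta,\zeta).
\end{equation}
In particular $\kappa_y$ does not depend on $\zeta$. Since no reflection is normal,
\[
\nu(y)+\kappa_y(y-x)=c\,\nu(x)\quad\text{with }c\ne0 .
\]
Comparing with the same relation for the pair $y,x$ gives $\kappa_x=\kappa_y/c$.

Choose $\zeta$ locally as a smooth function of the plane spanned by $y-x$ and $\nu(y)$, orthogonal to that plane. Differentiate \eqref{E:meet} in $x$ along a vector $e\in V\cap T_x\Gamma$. The plane is stationary, hence so is $\kappa_y$, and we find $S_xe=(\kappa_y/c)e=\kappa_xe$. Thus $S=\kappa_iI$ at every vertex $x_i$.

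If one $\kappa_i$ vanishes, then all do, and all normals are parallel. The $\xi_i$ then have a common nonzero tangential component, contrary to $\sum\ell_i\xi_i=0$. So all $\kappa_i\ne0$, and the four centers $o_i=x_i+\nu_i/\kappa_i$ coincide.

Extend $\kappa_i$ off our set as the mean curvature at $x_i$. Then $o_i$ is a function of $x_i$ alone. Differentiating $o_i=o_{i+1}$ gives $Do_i=0$, and hence $D\kappa_i=0$. Put
\[
\tau_i=\la x_i-o_i,\xi_{i-1}\ra=-\la x_i-o_i,\xi_i\ra\ne0 .
\]
On our set $\ell_i=\tau_i+\tau_{i+1}$, so $L=2\sum\tau_i$. Also $\kappa_i^{-2}-\tau_i^2$ is independent of $i$, being the squared distance from the center to the lines of the sides. Differentiating, we see that the form $\omega=\tau_iD\tau_i$ is independent of $i$. It is nonzero because the reflections are not normal.

Now $DL=0$ gives $\sum\tau_i^{-1}=0$ on our set. Differentiating once more gives $\sum\tau_i^{-3}=0$. Four numbers whose sum and sum of cubes vanish split into two opposite pairs. Hence $L=0$, a contradiction.
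\qed

\subsection{Proof of Theorem~\ref{T:transfer}}
Consider the following equations for functions $x_i,\xi_i,\ell_i$ of $z\in\R^m$, where $i\in\Z/n\Z$:
\[
x_{i+1}-x_i=\ell_i\xi_i,\qquad|\xi_i|^2=1,\qquad\la\xi_i-\xi_{i-1},\dee_jx_i\ra=0\quad(1\le j\le m).
\]
We add the conditions
\[
\ell_i>0,\quad\xi_i\ne\xi_{i-1},\quad\operatorname{rank}Dx_i\ge d-1,\quad\operatorname{rank}D(x_0,\xi_0)=m .
\]
Each condition has the form $g>0$ for a differential polynomial $g$; for the ranks, take sums of squares of minors. We replace it by the equation $gY^2=1$ with a new unknown $Y$. This gives a finite system to which Lemma~\ref{L:ritt} applies.

In an analytic solution, $Dx_i$ has rank exactly $d-1$. So $x_i$ maps locally onto an analytic hypersurface with normal $\xi_i-\xi_{i-1}$. The polygons $(x_i(z))$ are closed transversal trajectories for these mirrors, and they fill an open subset of the phase space. By hypothesis, therefore, there is no analytic solution. Lemma~\ref{L:ritt} gives an $N$ such that the equations and their derivatives up to order $N$ have no real solution.

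Let $r=N+3$ and let $\Gamma$ be $\mathcal C^r$. Suppose that $T^n-\id$ vanishes at $p$ together with its derivatives of order at most $r-1$. Then the functions $x_i,\xi_i,\ell_i$, $0\le i<n$, of the actual trajectories satisfy the system at $p$ to order $N$, which is impossible. Lemma~\ref{L:thin}(b) now shows that $P^n$ is thin.
\qed

\subsection{Proof of Theorem~\ref{T:four} for $d=2$}
The theorem of~\cite{glku} states that four-period orbits have measure zero in every planar domain with piecewise $\mathcal C^4$ boundary. Suppose that a reflective system of four curves exists, and choose one of its orbits without normal reflections. No three vertices of this orbit are collinear. So a narrow neighborhood of it, cut off by the four mirrors, is a piecewise smooth domain with an open set of four-period orbits. This contradicts~\cite{glku}, and Theorem~\ref{T:transfer} applies.
\qed

\subsection{Proof of Theorem~\ref{T:example}}
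We construct a Cantor set of flat pairs whose vertices are well separated on every mirror, and then join their jets into one boundary. Whitney's extension theorem is used for a similar purpose in the study of characteristic sets in the Heisenberg group~\cite{balogh}.

Put $r=n-1+\alpha$. Fix $1<\lambda<2$ and $\epsilon>0$ with
\[
r\lambda^{n+1}<n,\qquad\lambda^{-n}+n\epsilon<1 .
\]
For a small $\delta_0>0$ let
\[
\delta_{k+1}=\delta_k^\lambda,\qquad\eta_k=\delta_{k+1}/\delta_k,\qquad Q_k=\lfloor\eta_k^{\epsilon-1}\rfloor .
\]
No constant below depends on $k$ or $\delta_0$, and distances in $\R^n$ are taken in the maximum norm.

\medskip
\no\emph{The tree.}
The nodes are flat pairs $(f,z)$, and the root, in generation $0$, is $(f^0,0)$. The \emph{position} of a node is $t^f(z)\in\R^n$. Two nodes of generation $k$ are \emph{$j$-neighbors} if the $j$-th coordinates of their positions differ by at most $4\delta_k$. Let $M_k^j$ be the largest number of $j$-neighbors of a node of generation $k$, counting the node itself.

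At step $k$ let $i\equiv k\pmod n$, and assume that $M_k^i\le Q_k$. Color the nodes of generation $k$ with $0,\dots,Q_k-1$ so that distinct $i$-neighbors have different colors. For a node $(f,z)$ of color $\chi$, take all $z'$ such that
\[
|z'-z|\le c\delta_k,\qquad t_i^f(z')\in10\delta_{k+1}(\chi+Q_k\Z),\qquad t_{i+1}^f(z')\in10\delta_{k+1}\Z .
\]
Here $c$ is a small constant. Since $(t_i^f,t_{i+1}^f)$ are coordinates near $z$, the number of such $z'$ is comparable to $\eta_k^{-2}/Q_k$, that is, to $\eta_k^{-1-\epsilon}$. The children of $(f,z)$ are the flat pairs $(f',z')$ given by Lemma~\ref{L:flat}. By \eqref{E:move}, all nodes stay within $O(\delta_0)$ of the root.

The position of a child differs from $t^f(z')$ by $O(\delta_k^2)=o(\delta_{k+1})$. It is within $\delta_k$ of the position of the parent if $c$ is small. Hence nodes that are not $j$-neighbors have no children that are $j$-neighbors. Together with the coloring, this gives:
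\begin{equation}\label{E:sep}
\text{at step $k\equiv i$, children of different nodes are not $i$-neighbors.}
\end{equation}
So $M_{k+1}^i\le C\eta_k^{-1}$. Now let $j\ne i$. The points $z'$ of one parent lie on $O(\eta_k^{-\epsilon})$ level curves of $t_i^f$. On each curve $t_j^f$ is a bi-Lipschitz function of $t_{i+1}^f$. Therefore $M_{k+1}^j\le C\eta_k^{-\epsilon}M_k^j$.

For $k\equiv i$ these estimates over the preceding $n$ steps, or over all preceding steps if $k<n$, give
\[
M_k^i\le C^n\eta_k^{-\lambda^{-n}-(n-1)\epsilon}\le Q_k
\]
when $\delta_0$ is small. So the construction continues indefinitely.

Each infinite branch $p$ converges to a flat pair, with polynomials $f^p$ and position $t^p$. The point $t^p$ is within $\frac32\delta_k$ of the position of its ancestor in generation $k$. Let $\mathcal K\subset\R^n$ be the compact set of all $t^p$.

\medskip
\no\emph{The boundary.}
Let the last common node of two branches $p,q$ be in generation $k$. For each $i$, one of the steps $k+1,\dots,k+n$ is congruent to $i$ modulo $n$. So \eqref{E:sep} gives
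\[
\delta_k^{\lambda^{n+1}}=\delta_{k+n+1}\le|t_i^p-t_i^q|\le3\delta_k .
\]
Summing \eqref{E:move} along both branches with $\rho=\delta_k$, we get for $0\le j<n$
\[
|(f_i^p-f_i^q)^{(j)}(t_i^q)|\lesssim\delta_k^{n-j}\le|t_i^p-t_i^q|^{r-j},
\]
because $r\lambda^{n+1}<n$. These are the compatibility conditions of Whitney's extension theorem \cite[Ch.~VI, Theorem~4]{stein}. It provides functions $F_i\in\mathcal C^{n-1,\alpha}(\R)$, with norms bounded independently of $\delta_0$, such that $F_i$ and $f_i^p$ have the same $(n-1)$-jet at $t_i^p$ for every $p$.

For small $\delta_0$ we have $F_i''>0$ on a short interval containing all the $t_i^p$. The graphs of the $F_i$ over these intervals are short convex arcs, close to the vertices of our convex polygon and nearly orthogonal to its bisectors. They can therefore be joined into a closed convex $\mathcal C^{n-1,\alpha}$ curve of positive curvature. The reflection law involves only $1$-jets, so every point of $\mathcal K$ is an $n$-period orbit of this billiard. The vertices of an orbit are $\mathcal C^1$ functions on the phase space, so $\dimH P^n\ge\dimH\mathcal K$.

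\medskip
\no\emph{The dimension.}
Distribute a unit mass on $\mathcal K$ by dividing the mass of each node equally among its children. A node of generation $k$ then has mass at most $C^k(\delta_k/\delta_0)^{1+\epsilon}$. Distinct nodes of generation $k$ have positions more than $4\delta_k$ apart. So a set of diameter $\rho\in[\delta_{k+1},\delta_k)$ meets the descendants of at most one such node. With $s=\rho/\delta_{k+1}\le\eta_k^{-1}$, it meets the descendants of at most
\[
Cs(1+s/Q_k)\lesssim s^{1+\epsilon}
\]
of its children. Its mass is therefore $O(C^k(\rho/\delta_0)^{1+\epsilon})$. Since $C^k\le\rho^{-o(1)}$ as $\rho\to0$, the mass distribution principle gives $\dimH\mathcal K\ge1+\epsilon$.
\qed

\end{document}
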